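# The nonlinear Dvoretzky problem at the critical distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** How large a subset of an arbitrary $n$-point metric space embeds into Hilbert space with distortion $D$? The answer is known to be logarithmic in $n$ for $1<D<2$ and polynomial for $D>2$. We show that at $D=2$ it is $\exp((\log n)^{1/2+o(1)})$. The same holds for embeddings into ultrametrics and into every $L_p$, $1\le p<\infty$. We deduce that the polynomial exponent tends to $0$ as $D\downarrow2$, which answers a question of Naor and Tao. We also settle the distortion 2 case of the Hausdorff dimension version of the problem, and locate the phase transition for $L_p$, $p>2$.

## 1. Introduction

Logarithms are to base 2, and $L_p=L_p[0,1]$. Let $R_p(D,n)$ be the largest $m$ such that every $n$-point metric space has an $m$-point subset that embeds into $L_p$ with distortion at most $D$. Using $\ell_p$ gives the same function. Define $R_{\rm UM}(D,n)$ likewise for embeddings into ultrametrics. Finite ultrametrics embed isometrically into $L_2$, and $L_2$ embeds isometrically into $L_p$. Hence $R_{\rm UM}\le R_2\le R_p$.

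### Previous results

Bourgain, Figiel and Milman [BFM] proved that $R_2(D,n)\ge c(D)\log n$ for all $D>1$. Bartal, Linial, Mendel and Naor [BLMN1] found a phase transition. For $1<D<2$ one has $R_2(D,n)=\Theta_D(\log n)$, while for $D>2$
$$n^{c(D)}\le R_{\rm UM}(D,n)\le R_2(D,n)\le n^{C(D)},\qquad 0<c(D)\le C(D)<1 .$$
To my knowledge, the following questions have remained open.

* **Distortion 2.** The best bounds were those inherited from the two sides, namely $c\log n\le R_2(2,n)\le n^{1-c}$. The problem is recorded in [NT, §1.2] and [MN, §1.2].
* **Distortion $2+\varepsilon$.** One can take $c(2+\varepsilon)\gtrsim\varepsilon/\log(2/\varepsilon)$ [BLMN1, NT]. Naor and Tao [NT, §1.2] asked whether the optimal exponent for ultrametrics must tend to $0$ as $\varepsilon\downarrow0$.
* **Hausdorff dimension.** Mendel and Naor [MN] proved that a compact space of positive finite dimension has a subset of positive dimension with Euclidean distortion at most $2+\varepsilon$. They showed that this fails for distortion below 2, and left distortion 2 open.
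* **The range $p>2$.** The bound $R_p(D,n)=O(\log n)$ was proved in [BLMN2] for $D<\min\{2,2^{2/p}\}$. For $p>2$, the range $2^{2/p}\le D\le2$ was left open there.

### New results

Below, $C$ denotes an absolute constant.

**Theorem 1.** (a) For every $n$,
$$R_{\rm UM}(2,n)\ge 2^{\lfloor\sqrt{(\log n)/21}\rfloor}.$$
(b) For $1\le p<\infty$ and $n\ge n_0(p)$,
$$R_p(2,n)\le R_p\Big(2+\frac1{5\log n},\,n\Big)\le 2^{C\sqrt{\log n\,\log\log n}} .$$

**Theorem 2.** For $1\le p<\infty$ and $0<\varepsilon<\varepsilon_0(p)$,
$$\limsup_{n\to\infty}\frac{\log R_p(2+\varepsilon,n)}{\log n}\le C\sqrt{\varepsilon\log(1/\varepsilon)} .$$

**Theorem 3.** For every $\alpha\in(0,\infty)$ there is a compact metric space of Hausdorff dimension $\alpha$ with the following property. Every subset that embeds with distortion at most 2 into some $L_p$, $1\le p<\infty$, has Hausdorff dimension 0.

**Theorem 4.** For $1\le p<\infty$ and $1<D<2$, we have $R_p(D,n)=\Theta_{p,D}(\log n)$.

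Two quantitative gaps remain. The exponents in Theorem 1 differ by a factor of order $\sqrt{\log\log n}$. The exponent in Theorem 2 is located only between the orders $\varepsilon/\log(1/\varepsilon)$ and $\sqrt{\varepsilon\log(1/\varepsilon)}$.

### Method

The starting point is the paper *On metric Ramsey-type dichotomies* [BLMN3], which builds on [BKRS, BBM]. Its key idea is that a space without a large nearly equilateral subset must contain a large binary hierarchy. For $D>2$, balancing the two outcomes gives a subset of one of these types of size $\exp(c(D)\sqrt{\log n})$. Its extremal examples for $D<2$ place a Ramsey graph at each level of a hierarchy.

Section 2 proves a dichotomy of this kind with no slack in the distortion. Sections 4 and 5 place a pseudorandom obstruction at each level of a binary hierarchy. In contrast to [BLMN3], all the levels have almost the same scale. The spaces so obtained have no large Euclidean subsets of any shape. Section 6 amplifies them by metric composition, as in [BLMN1, BLMN3, MN].

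## 2. The lower bound

Let $(X,d)$ be a finite metric space, and let $B(x,r)$ denote a closed ball. Call $S\subseteq X$ *good* if it carries an ultrametric $u$ with $d\le u\le2d$. Subsets of good sets are good. So is any set whose nonzero distances lie in an interval $[t,2t]$.

**Gluing.** Let $S_1,S_2$ be disjoint good sets of diameter at most $2t$, with all distances between them in $[t,2t]$. Then $S_1\cup S_2$ is good. Indeed, if $u_i$ is the ultrametric on $S_i$, use $\min\{u_i,2t\}$ on $S_i$ and $2t$ between the two sets.

In Lemmas 5–7, $s\ge2$ is an integer and **$X$ has no good subset of size $s$**.

**Lemma 5.** Let $Y\subseteq X$ and $N=|Y|>2s$. There are $r>0$ and $A,B\subseteq Y$, each of size at least $N/(4s^2)$ and diameter at most $2r$, with $d(A,B)>r$.

*Proof.* Take all balls in $Y$, and put $\delta=1/(2s)$. Let $\rho(x)$ be the least radius with $|B(x,\rho(x))|\ge\delta N$. Then $\rho(x)>0$, and the open ball of radius $\rho(x)$ about $x$ has fewer than $\delta N$ points. Put
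$$E_x=\{y\in Y:\ \rho(y)\le\rho(x),\ d(x,y)>2\rho(x)\}.$$

Suppose that $|E_x|<\delta N$ for all $x$. Repeatedly select a remaining point $x$ with largest $\rho(x)$, and delete this open ball together with $E_x$. Each step deletes fewer than $N/s$ points, so we can select $x_1,\dots,x_s$. For $i<j$ we have $\rho(x_j)\le\rho(x_i)\le d(x_i,x_j)\le2\rho(x_i)$. The ultrametric $2\max\{\rho(x_i),\rho(x_j)\}$, $i\ne j$, shows that this set is good, a contradiction.

So some $x$ has $|E_x|\ge\delta N$. Put $r=\rho(x)$ and $A=B(x,r)$. Since
$$\sum_{z\in Y}|B(z,r)\cap E_x|=\sum_{y\in E_x}|B(y,r)|\ge\delta N|E_x|,$$
some set $B=B(z,r)\cap E_x$ has at least $\delta^2N$ points. The triangle inequality gives $d(A,B)>r$. ∎

**Lemma 6.** Let $A,B\subseteq X$ be nonempty, with $\operatorname{diam}A\le2r$ and $d(A,B)\ge r>0$. Let $0<\beta<1$. There are $A'\subseteq A$, $B'\subseteq B$ and $\tau:B'\to[r,\infty)$ such that:

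* $|A'|\ge|A|/s$ and $|B'|\ge\beta|B|$;
* for each $b\in B'$, at most $\beta|A|$ points $a\in A'$ have $d(a,b)\notin[\tau(b),2\tau(b)]$.

*Proof.* Start with $A_0=A$. While some $x\in A_0$ has $|A_0\cap B(x,r)|<|A|/s$, delete $B(x,r)$ from $A_0$. The centres used have mutual distances in $(r,2r]$, so there are fewer than $s$ of them. The process therefore ends with $A_0\neq\emptyset$, and then $|A_0\cap B(x,r)|\ge|A|/s$ for all $x\in A_0$.

Let each $b\in B$ mark the $\lceil\beta|A_0|\rceil$ points of $A_0$ nearest to it, breaking ties arbitrarily. Some $x\in A_0$ is marked by at least $\beta|B|$ points. Let $B'$ be the set of these points, and put $A'=A_0\cap B(x,r)$ and $\tau(b)=d(x,b)$.

For $a\in A'$ and $b\in B'$ we have $d(a,b)\le r+\tau(b)\le2\tau(b)$. Fewer than $\beta|A_0|$ points of $A_0$ are strictly closer to $b$ than $x$ is. ∎

**Lemma 7.** Let $Y\subseteq X$ and $|Y|>2s$. There are $t>0$ and disjoint $A^*,B^*\subseteq Y$, each of size at least $|Y|/(2^{13}s^7)$ and diameter at most $2t$, such that at most a $1/(4s)$ fraction of the pairs in $A^*\times B^*$ have distance outside $[t,2t]$.

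*Proof.* Take $A,B,r$ from Lemma 5, and put $\beta=1/(32s^2)$. Apply Lemma 6 to $(A,B)$ with parameter $\beta^2$, obtaining $A_1,B_1,\tau$. Apply it again to $(B_1,A_1)$ with parameter $\beta$, obtaining $B_2\subseteq B_1$, $A_2\subseteq A_1$ and $\sigma:A_2\to[r,\infty)$. Then
$$|A_2|\ge\beta|A|/s,\qquad |B_2|\ge|B_1|/s\ge\beta^2|B|/s .$$
The fraction of pairs in $A_2\times B_2$ that fail
$$d(a,b)\in[\sigma(a),2\sigma(a)]\cap[\tau(b),2\tau(b)]\tag{1}$$
is at most $\beta^2|A|/|A_2|+\beta|B_1|/|B_2|\le2\beta s$.

Let $t\ge r$ be a median of $\sigma$ on $A_2$. If $\tau\ge t$ on at least half of $B_2$, put $A^*=\{a\in A_2:\sigma(a)\le t\}$ and $B^*=\{b\in B_2:\tau(b)\ge t\}$. Otherwise reverse both inequalities. In either case we keep at least half of each set, and $t$ lies between $\sigma(a)$ and $\tau(b)$ for all $(a,b)\in A^*\times B^*$. Thus (1) implies $d(a,b)\in[t,2t]$. The fraction of failures in $A^*\times B^*$ is at most $8\beta s=1/(4s)$. ∎

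*Proof of Theorem 1(a).* We use the recursion of Erdős and Hajnal [EH]. Let $k\ge1$, $s=2^k$ and $|X|\ge2^{21k^2}$. Suppose that $X$ has no good subset of size $s$. Put $Q=2^{14}s^7\le2^{21k}$. We show by induction on $j\le k$ that every $Y\subseteq X$ with $|Y|\ge Q^j$ contains a good set of size $2^j$. The case $j=k$ is then a contradiction.

The case $j=0$ is trivial. For $j\ge1$ apply Lemma 7, and call a pair in $A^*\times B^*$ exceptional if its distance is outside $[t,2t]$. At least half of the points of $A^*$ have at most $|B^*|/(2s)$ exceptional partners. These points number at least $Q^{j-1}$, so they contain a good set $S_1$ of size $2^{j-1}$.

Delete from $B^*$ all exceptional partners of points of $S_1$. At least $|B^*|/2\ge Q^{j-1}$ points remain, so they contain a good set $S_2$ of size $2^{j-1}$. By gluing, $S_1\cup S_2$ is good. ∎

## 3. Distance gaps in $L_p$ give Hilbertian margins

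The upper bounds use only the following property of $L_p$.

**Lemma 8.** For $1\le p<\infty$ there is a constant $C_p$ with the following property. Given $0<\kappa\le1/2$ and $0\le t\le2$, there are maps $\varphi,\psi$ from the unit ball of $L_p$ to the unit ball of a Hilbert space such that
$$\langle\varphi(x),\psi(y)\rangle\le-\kappa^{C_p}\ \text{ if }\|x-y\|_p\le t,\qquad
\langle\varphi(x),\psi(y)\rangle\ge\kappa^{C_p}\ \text{ if }\|x-y\|_p\ge t+\kappa .$$

*Proof.* Implied constants depend only on $p$. Let $0<\delta<1/2$ and $G=\{\pm(1+\delta)^i:i\in\mathbb Z\}$. For $x$ in the unit ball, obtain $\tilde x$ by rounding each nonzero value of $x$ towards zero into $G$. Then $\|\tilde x\|_p\le1$ and $\|x-\tilde x\|_p\le\delta$. Hence
$$\|\tilde x-\tilde y\|_p^p=\|x-y\|_p^p+O(\delta).$$

For real $a,b$ put $F(a,b)=|a-b|^p-|a|^p-|b|^p$. This vanishes when $ab=0$, and by the mean value theorem
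$$|F(a,b)|=O\big(\min\{|a|,|b|\}\max\{|a|,|b|\}^{p-1}\big).$$
Let $F_\delta(a,b)=F(a,b)$ if $ab\neq0$ and $\delta\le|a/b|\le1/\delta$, and let $F_\delta(a,b)=0$ otherwise. Then $|F-F_\delta|=O(\delta(|a|^p+|b|^p))$.

Define vectors in $\ell_2(G)$ by $v(0)=w(0)=0$ and, for $a,b\in G$,
$$v(a)=|a|^{p/2}e_a,\qquad w(b)=\sum_{a\in G}F_\delta(a,b)\,|a|^{-p/2}e_a .$$
Then $\langle v(a),w(b)\rangle=F_\delta(a,b)$. The sum has $O(\delta^{-2})$ nonzero coefficients, and each has square $O(\delta^{-p}|b|^p)$. So in $L_2([0,1];\ell_2(G))$ we have $\|v\circ\tilde x\|\le1$ and $\|w\circ\tilde y\|=O(\delta^{-1-p/2})$.

Append two real coordinates:
$$\Phi(x)=\big(v\circ\tilde x,\ \|\tilde x\|_p^p,\ 1\big),\qquad
\Psi(y)=\big(w\circ\tilde y,\ 1,\ \|\tilde y\|_p^p-t^p-\kappa^p/2\big).$$
Then
$$\langle\Phi(x),\Psi(y)\rangle=\|x-y\|_p^p-t^p-\kappa^p/2+O(\delta).$$
Take $\delta=c_p\kappa^p$, with $c_p$ so small that the error is at most $\kappa^p/4$. Since $(t+\kappa)^p\ge t^p+\kappa^p$, the inner product is at most $-\kappa^p/4$ in the first case and at least $\kappa^p/4$ in the second. Divide $\Phi$ and $\Psi$ by a common upper bound $\kappa^{-O(1)}$ for their norms. ∎

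## 4. The construction

Let $L$ be an integer larger than a suitable absolute constant. Put
$$m=\lceil4\sqrt{L\log L}\rceil,\qquad q=2^m,\qquad s=s_L=q^{100},\qquad\eta=\eta_L=\frac1{4(L+1)} .$$
Note that $q$ grows faster than every power of $L$. Sections 4 and 5 prove the following.

**Theorem 9.** There is a metric space $X_L$ with $2^L$ points and all nonzero distances in $[1,5/2]$ with the following property. Whenever $1\le p<\infty$ and $L\ge L_0(p)$, no $s_L$-point subset of $X_L$ embeds into $L_p$ with distortion at most $2+\eta_L$.

Theorem 1(b) follows by taking $L=\lceil\log n\rceil$ and any $n$ points of $X_L$.

### Two small-bias sets

Let $\Gamma=\mathbb F_2^{43m}$, $M=|\Gamma|=q^{43}$ and $K=M/q$. The next lemma uses the standard random construction of small-bias sets (cf. [AR]).

**Lemma 10.** There are probability measures $\mu,\nu$ on $\Gamma$, with supports $U,V$ of size at most $q^7$, such that:

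1. $|\mathbb E_\mu\chi|\le q^{-3}$ and $|\mathbb E_\nu\chi|\le q^{-3}$ for every nontrivial character $\chi$ of $\Gamma$;
2. no three elements of $\mathcal C:=U+V$, repetitions allowed, sum to $0$.

In particular $0\notin\mathcal C$, so $U\cap V=\emptyset$.

*Proof.* Let $\mu,\nu$ be the empirical measures of two independent samples, each of $q^7$ independent uniform elements. By Hoeffding's inequality, property 1 fails with probability at most $4Me^{-q/2}$.

In characteristic 2, a sum of three entries of one sample is uniform even if indices repeat. So property 2 fails with probability at most $(q^7)^6/M=1/q$. ∎

### The metric

Let $X=\{0,1\}^L$. The *level* of a pair of distinct points $x,y$ is the largest $\ell$ with $x_\ell\ne y_\ell$. In every triangle, two sides have the same level and the third has a lower level.

Choose independent uniform *labels* $h_\ell(x)\in\Gamma$ for $1\le\ell\le L$ and $x\in X$. A pair $\{x,y\}$ is a *$j$-conflict* if $h_j(x)+h_j(y)\in\mathcal C$. By Lemma 10, for each $j$ the $j$-conflicts form a triangle-free graph.

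A pair of level $\ell$ is *allowed* if it is not a $j$-conflict for any $j>\ell$. Let $Z_\ell$ be the graph of allowed pairs of level $\ell$, and let $Z=\bigcup_\ell Z_\ell$. We will use that **$Z_\ell$ depends only on the labels $h_j$ with $j>\ell$**.

An edge $\{x,y\}$ of $Z_\ell$ is *short* if $h_\ell(x)+h_\ell(y)\in U$, and *long* if $h_\ell(x)+h_\ell(y)\in V$. Put $a_\ell=1+\ell\eta$. For distinct $x,y$ of level $\ell$ define
$$d(x,y)=\begin{cases}a_\ell&\text{if the pair is short},\\ 2a_{\ell+1}&\text{if the pair is long},\\ 3/2&\text{otherwise.}\end{cases}$$

**Lemma 11.** For every choice of labels, $d$ is a metric.

*Proof.* All nonzero distances lie in $[1,5/2]$. So if $d(x,z)>d(x,y)+d(y,z)$, then $\{x,z\}$ is long and the other two sides are short. Let $\ell$ be the level of $\{x,z\}$.

If both short sides have level $j>\ell$, their sum is $2a_j\ge2a_{\ell+1}$, a contradiction. Otherwise one of them, say $\{y,z\}$, has level $\ell$, and $\{x,y\}$ has a lower level. Then
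$$h_\ell(x)+h_\ell(y)=\big(h_\ell(x)+h_\ell(z)\big)+\big(h_\ell(y)+h_\ell(z)\big)\in V+U .$$
So $\{x,y\}$ is not allowed and cannot be short. ∎

Call $S\subseteq X$ *separable* if for each $\ell$ there are maps $\varphi,\psi$ from $S$ to the unit ball of a Hilbert space such that, for all $x,y\in S$ of level $\ell$,
$$\langle\varphi(x),\psi(y)\rangle\le-1/q\ \text{ if $\{x,y\}$ is short},\qquad
\langle\varphi(x),\psi(y)\rangle\ge1/q\ \text{ if $\{x,y\}$ is long}.\tag{2}$$

**Lemma 12.** If $L\ge L_0(p)$, every $S\subseteq X$ that embeds into $L_p$ with distortion at most $2+\eta$ is separable.

*Proof.* Scale the embedding $f$ so that
$$d(x,y)/8\le\|f(x)-f(y)\|_p\le(2+\eta)\,d(x,y)/8,$$
and translate its image into the unit ball. Short pairs of level $\ell$ are mapped to distance at most $t=(2+\eta)a_\ell/8$. Since $a_\ell\le5/4$, long pairs of level $\ell$ are mapped to distance at least $(2a_\ell+2\eta)/8\ge t+\eta/16$. Apply Lemma 8 with $\kappa=\eta/16$. For $L\ge L_0(p)$ we have $\kappa^{C_p}\ge1/q$. ∎

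It remains to find labels for which no set of size $s$ is separable.

## 5. There are no large separable sets

We first show that $Z$ has no large independent set. Consequently, a large set $S$ must span many allowed pairs at many levels. We then show that if $S$ is separable, many of its labels at these levels can be partly predicted from a short description. Random labels admit no such description.

Put $k=\lfloor12L/m\rfloor$. Since $k\log(2L+1)\le(3+o(1))\sqrt{L\log L}$, for large $L$ we have
$$(k+1)!\le(2L+1)^k<q/2.\tag{3}$$

### 5.1 Independent sets in $Z$

**Lemma 13.** With probability at least $1-2^{-Lq}$, the graph $Z$ has no independent set of size $q$.

*Proof.* Consider a set $T\subseteq X$ of size $q$ and rooted forests $F_1,\dots,F_L$ on $T$, with $e$ edges in total. There are at most $2^{Lq}$ choices for $T$. There are at most $2^{Lq}$ choices for the set of pairs $(x,j)$ such that $x$ is not a root of $F_j$. That set has size $e$, and given it there are at most $q^e$ choices of parents.

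The probability that every edge of every $F_j$ is a $j$-conflict is $(|\mathcal C|/M)^e\le q^{-2e}$. Hence, except with probability
$$2^{2Lq}\,q^{-3Lq/m}=2^{-Lq},$$
every such system of conflict forests has $e<3Lq/m$. Assume this holds.

Suppose that $T$ is independent in $Z$ and $|T|=q$. Colour each pair in $T$ by some $j$ for which it is a $j$-conflict. There is no monochromatic triangle. Take a spanning forest of each colour class. It has at least half as many edges as the class has nonisolated vertices. So a vertex meets fewer than $6L/m$ colours on average, and at least $q/2$ vertices meet at most $k$ colours.

We now use a standard local Ramsey bound. An edge-coloured complete graph with no monochromatic triangle, in which each vertex meets at most $k$ colours, has at most $(k+1)!$ vertices. This is clear for $k=0$. In general, the neighbours of a fixed vertex in a given colour span no edge of that colour, so within that set each of them meets at most $k-1$ colours. Induction gives at most $1+k\cdot k!\le(k+1)!$ vertices.

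Thus $q/2\le(k+1)!$, contradicting (3). ∎

### 5.2 Compression

Fix $S\subseteq X$ with $|S|=s$. A *code* is a string of $4s$ bits. Its first $s$ bits specify a set $W\subseteq S$. A *decoder* takes a code and a graph on $S$, and outputs for each $x\in W$ a list $\Lambda(x)\subseteq\Gamma$ of size at most $K$.

**Lemma 14.** There is a decoder, chosen independently of the labels, with the following property. If $S$ is separable, then for every $\ell$ there is a code such that, on input this code and the graph $Z_\ell[S]$:

1. $h_\ell(x)\in\Lambda(x)$ for all $x\in W$;
2. every vertex of $Z_\ell[S\setminus W]$ has degree less than $s/q^3$.

*Proof.* Write $h=h_\ell$. Neighbours are taken in $Z_\ell[S]$. We describe the code and its decoding together. If an input is malformed or would produce a list larger than $K$, the decoder outputs empty lists.

*Step 1: neighbourhoods with few labels.* Start with $S^*=S$, and let $N(x)$ denote the set of neighbours of $x$ in the current $S^*$. Suppose there are $x\in S^*$ and $\Lambda\subseteq\Gamma$ with
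$$|N(x)|\ge s/q^3,\qquad|\Lambda|\le K,\qquad|N'|\ge|N(x)|/2,$$
where $N'=\{y\in N(x):h(y)\in\Lambda\}$. Then record $x$, $\Lambda$ and the subset $N'$ of $N(x)$. Give each point of $N'$ the list $\Lambda$, and delete $N'$ from $S^*$. Repeat for as long as possible.

The decoder knows the current $N(x)$, so recording $N'$ takes $|N(x)|\le2|N'|$ bits. Over all rounds this is at most $2s$ bits. There are at most $2q^3$ rounds. Recording their number and all the pairs $(x,\Lambda)$ takes $O(q^3M)$ bits.

From now on, $S^*$ and $N(x)$ have their final values. Call $x\in S^*$ *heavy* if $|N(x)|\ge s/q^3$. Let $W$ consist of $S\setminus S^*$ and the heavy points. Then assertion 2 holds, and it remains to give lists to the heavy points. By the stopping rule:

$(*)$ If $x$ is heavy and $|\Lambda|\le K$, then more than $s/(2q^3)$ points of $N(x)$ have labels outside $\Lambda$.

*Step 2: a small sample.* We claim that there is $R\subseteq S$ with $|R|\le r:=q^{46}$ such that
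$$|h(N(x)\cap R)|\ge K\quad\text{for every heavy }x.\tag{4}$$
Draw independent uniform points of $S$ in $K$ blocks, each of length $b=\lceil2q^3\ln(2sK)\rceil\le q^4$. Fix a heavy $x$. Suppose that before a given block, the sampled points of $N(x)$ show fewer than $K$ labels. By $(*)$, the conditional probability that the block adds no new such label is at most $e^{-b/(2q^3)}\le1/(2sK)$. A union bound over points and blocks proves the claim.

Take $\varphi,\psi$ as in (2). Project orthogonally onto the span of $\psi(R)$, and identify this span with a subspace of $\mathbb R^r$. This preserves $\langle\varphi(x),\psi(y)\rangle$ for $y\in R$.

Fix in advance a $1/(2q)$-net in the unit ball of $\mathbb R^r$, of size at most $(5q)^r$. For $y\in R$, let $\tilde\psi(y)$ be a net point nearest to $\psi(y)$. Record $R$, $h|_R$ and $\tilde\psi$. This takes $O(r^2\log q)$ bits. Including $W$, the whole code has $3s+O(q^{93})\le4s$ bits, and we pad it with zeros.

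*Step 3: the list of a heavy point $x$.* Put $T=h(N(x)\cap R)$ and $\tau=|T|/M$. By (4), $\tau\ge1/q$. For $w\in T$, let $y_w$ be the lexicographically first point of $N(x)\cap R$ with label $w$. Define $g:\Gamma\to\mathbb R^r$ by $g(w)=\tilde\psi(y_w)$ on $T$ and $g=0$ elsewhere. Write $(\mu*g)(u)=\sum_v\mu(v)g(u+v)$. The decoder can compute
$$\Lambda(x)=\Big\{u\in\Gamma:\ \big\|((\nu-\mu)*g)(u)\big\|\ge\frac1{2q}(\mu*1_T)(u)\Big\}.$$

We check that $u=h(x)$ belongs to this list. If $v\in V$ and $u+v\in T$, then $\{x,y_{u+v}\}$ is long, so $\langle\varphi(x),g(u+v)\rangle\ge1/(2q)$. If $v\in U$ and $u+v\in T$, then the pair is short and the inner product is at most $-1/(2q)$. Therefore
$$\big\langle\varphi(x),((\nu-\mu)*g)(u)\big\rangle\ge\frac1{2q}\big((\nu+\mu)*1_T\big)(u).$$
Since $\|\varphi(x)\|\le1$, it follows that $h(x)\in\Lambda(x)$.

Finally we bound the size of the list. By Lemma 10 and Parseval's identity, for uniform $u\in\Gamma$,
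$$\mathbb E\,\big\|((\nu-\mu)*g)(u)\big\|^2\le4q^{-6}\tau,\qquad
\mathbb E\,\big((\mu*1_T)(u)-\tau\big)^2\le q^{-6}\tau .$$
Every $u\in\Lambda(x)$ satisfies $(\mu*1_T)(u)<\tau/2$ or $\|((\nu-\mu)*g)(u)\|\ge\tau/(4q)$. By Markov's inequality,
$$\frac{|\Lambda(x)|}M\le\frac{4q^{-6}}\tau+\frac{64q^{-4}}\tau\le68q^{-3}\le\frac1q .$$
Thus $|\Lambda(x)|\le K$. ∎

### 5.3 Proof of Theorem 9

Fix a set $S$ of size $s$ and one code for each level. The codes specify sets $W_1,\dots,W_L\subseteq S$. Call this choice *correct* if, for every $\ell$, decoding the $\ell$-th code with the graph $Z_\ell[S]$ gives lists that contain $h_\ell(x)$ for all $x\in W_\ell$.

Reveal the labels in the order $h_L,h_{L-1},\dots,h_1$. The lists at level $\ell$ are determined before $h_\ell$ is revealed, and each has density at most $1/q$ in $\Gamma$. So a fixed choice is correct with probability at most $q^{-\sum_\ell|W_\ell|}$.

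There are at most $2^{Ls}\cdot2^{4Ls}$ choices of $S$ and the codes. Hence, except with probability $2^{5Ls}q^{-6Ls/m}=2^{-Ls}$, every correct choice satisfies
$$\sum_{\ell=1}^L|W_\ell|<6Ls/m.\tag{5}$$
Fix labels for which this and the conclusion of Lemma 13 both hold, and let $X_L=(X,d)$. The labels do not depend on $p$.

Suppose that $S$ is separable and $|S|=s$. Lemma 14 gives a correct choice of codes, so (5) holds. Thus at least $s/2$ points of $S$ lie in at most $k$ of the sets $W_\ell$. Give each such point $x$ the *type*
$$\{(\ell,x_\ell):x\in W_\ell\}\subseteq\{1,\dots,L\}\times\{0,1\}.$$
By (3) there are at most $(2L+1)^k<q/2$ types. So some set $S'$ of at least $s/q$ points has a single type.

If a level $\ell$ occurs in this type, all points of $S'$ agree in coordinate $\ell$, so $S'$ contains no pair of level $\ell$. If $\ell$ does not occur, then $S'\cap W_\ell=\emptyset$, so $Z_\ell[S']$ has maximum degree less than $s/q^3$. Hence $Z[S']$ has maximum degree at most $Ls/q^3$. It therefore has an independent set of size at least
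$$\frac{s/q}{Ls/q^3+1}\ge\frac{q^2}{L+1}\ge q .$$
This contradicts the choice of labels. So no set of size $s$ is separable, and Lemma 12 completes the proof. ∎

## 6. Proofs of Theorems 2–4

### Composition

Let $(Y_i,d_i)$, $i=1,2,\dots$, be a finite or infinite sequence of finite metric spaces with nonzero distances in $[1,5/2]$. Let $\rho_0=1$ and $0<\rho_i\le\rho_{i-1}/3$. On $\prod_iY_i$ put
$$d(x,y)=\rho_{i-1}\,d_i(x_i,y_i),$$
where $i$ is the first index with $x_i\ne y_i$.

This is a metric. Given three distinct points, consider the first coordinate in which they do not all agree. If the three entries are distinct, use the triangle inequality in that factor. Otherwise the triangle has two equal sides and a shorter third side.

Suppose that $S\subseteq\prod_iY_i$ embeds into $L_p$ with distortion at most $D$. Let $b_i$ be the largest size of a subset of $Y_i$ that does so. Then
$$S\text{ has at most }b_1b_2\cdots b_i\text{ distinct prefixes of length }i.\tag{6}$$
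Indeed, fix a prefix of length $i-1$, and choose one point of $S$ for each of its extensions to length $i$ that occurs in $S$. These points form a rescaled copy of a subset of $Y_i$, so there are at most $b_i$ of them.

### Proof of Theorem 2

Put $L=\lfloor1/(4\varepsilon)\rfloor-1$. Then $\eta_L\ge\varepsilon$, and $L\ge L_0(p)$ when $\varepsilon$ is small. Compose $j=\lceil(\log n)/L\rceil$ copies of $X_L$ with $\rho_i=3^{-i}$, and keep any $n$ points. By Theorem 9 and (6),
$$R_p(2+\varepsilon,n)\le s_L^{\,j}\le s_L\,n^{(\log s_L)/L}.$$
Finally, $(\log s_L)/L=O\big(\sqrt{(\log L)/L}\big)=O\big(\sqrt{\varepsilon\log(1/\varepsilon)}\big)$. ∎

### Proof of Theorem 3

Take a large integer $L_*\ge2\alpha$ and put $\lambda_i=L_*+i$. Compose the spaces $Y_i=X_{\lambda_i}$, $i\ge1$, with
$$\rho_i=2^{-(\lambda_1+\dots+\lambda_i)/\alpha}.$$
The metric induces the product topology, so the space is compact.

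There are $\rho_i^{-\alpha}$ cylinders of depth $i$, each of diameter at most $\frac52\rho_i$. So the Hausdorff dimension is at most $\alpha$. A set $E$ with $\rho_i\le\operatorname{diam}E<\rho_{i-1}$ lies in one cylinder of depth $i$. That cylinder has uniform product measure $\rho_i^\alpha\le(\operatorname{diam}E)^\alpha$. By the mass distribution principle, the dimension is exactly $\alpha$.

Let $S$ embed into $L_p$ with distortion at most 2. Theorem 9 applies to all but finitely many factors, and $\log s_L=o(L)$. By (6), $S$ meets only $2^{o(\lambda_1+\dots+\lambda_i)}=\rho_i^{-o(1)}$ cylinders of depth $i$. Hence $S$ has Hausdorff dimension 0. ∎

### Proof of Theorem 4

The lower bound is in [BFM]. For the upper bound, let $H$ be an $r\times r$ Hadamard matrix. Define a metric on $x_1,\dots,x_r,y_1,\dots,y_r$ by setting $d(x_i,y_j)=1$ when $H_{ij}=-1$, and all other nonzero distances equal to 2.

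Suppose that this space embeds into $L_p$ with distortion at most $D<2$. Scale the embedding so that it multiplies distances by factors in $[1/4,D/4]$, and translate its image into the unit ball. Apply Lemma 8 with $t=D/4$ and $\kappa=(2-D)/4$. We obtain vectors $\varphi_i,\psi_j$ of norm at most 1 with $H_{ij}\langle\varphi_i,\psi_j\rangle\ge\gamma:=\kappa^{C_p}$ for all $i,j$. Since $H$ has operator norm $\sqrt r$,
$$\gamma r^2\le\sum_{i,j}H_{ij}\langle\varphi_i,\psi_j\rangle\le r^{3/2}.$$
This is false once $r>\gamma^{-2}$. So there is a finite graph $G_0=G_0(p,D)$ whose $\{1,2\}$-metric (1 on edges, 2 on non-edges) does not embed into $L_p$ with distortion at most $D$.

We now use the following fact from [BLMN2, §2]. For every finite graph $G_0$ there is a constant $C_0$ such that, for all large $n$, some $n$-vertex graph contains an induced copy of $G_0$ in every set of at least $C_0\log n$ vertices. The $\{1,2\}$-metric of that graph shows that $R_p(D,n)\le C_0\log n$. ∎
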